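# Deterministic Fully Dynamic k-Connectivity in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic data structure for an undirected graph under edge insertions and deletions. It finds minimum vertex cuts and minimum edge cuts of size at most $k$, both between query vertices and globally. The amortized time per operation is $2^{O(k^2)}\log^{O(1)}n$, and the exponent of the logarithm does not depend on $k$. Polylogarithmic time was previously known only for connectivity, 2-edge-connectivity and biconnectivity.

## 1. Introduction

### Previous results

Fully dynamic connectivity has deterministic amortized update time $O(\log^2 n/\log\log n)$, due to Wulff-Nilsen [WN13]. The best randomized bound is $O(\log n(\log\log n)^2)$ [HHKPT23]. Holm, de Lichtenberg and Thorup [HLT01] gave deterministic polylogarithmic bounds for connectivity, 2-edge-connectivity and biconnectivity. Recently, Meierhans, Probst Gutenberg and Yeh [MPY26] obtained a randomized polylogarithmic worst-case bound for 2-edge-connectivity.

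No polylogarithmic bound was known for any higher connectivity in general graphs.

| Problem, for fixed $c\ge3$ | Best previous fully dynamic bound | Here |
|---|---|---|
| $s$–$t$ $c$-edge-connectivity | $n^{o(1)}$, Jin and Sun [JS21] | $\log^{O(1)}n$ |
| Global $c$-edge-connectivity | $n^{o(1)}$ [JST24, EHL26] | $\log^{O(1)}n$ |
| $c$-vertex-connectivity, $s$–$t$ or global | polynomial in $n$, to my knowledge; see [EGIN97] | $\log^{O(1)}n$ |

Christiansen and Rotenberg [CR26] note that even triconnectivity has no polylogarithmic fully dynamic algorithm. See [AHKR26] for the insertions-only vertex problem.

### New results

Let $\kappa(s,t)$ and $\lambda(s,t)$ be the maximum numbers of internally vertex-disjoint and of edge-disjoint $s$–$t$ paths. Let $\kappa(G)$ and $\lambda(G)$ be the vertex and edge connectivity of $G$. Throughout, $k\ge1$, and $\tau$ stands for a bound of the form $2^{O(k^2)}\log^{O(1)}n$ with absolute implied constants.

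**Theorem 1.** There is a deterministic data structure for an initially empty simple graph $G$ on $n$ vertices that supports edge insertions, edge deletions and the following queries.

1. Given $s\neq t$, return $\min(\kappa(s,t),k+1)$ and $\min(\lambda(s,t),k+1)$.
2. Return $\min(\kappa(G),k+1)$ and $\min(\lambda(G),k+1)$.
3. Given $s,t$ and a set $F$ of at most $k$ other vertices, decide whether $s$ and $t$ are connected in $G-F$.

Queries 1 and 2 also return a minimum cut whenever a cut of size at most $k$ exists. Initialization takes time $n\tau$, and each operation takes amortized time $\tau$.

The time is polylogarithmic for every fixed $k$, and is $n^{o(1)}$ for $k=o(\sqrt{\log n})$. All bounds here are amortized, including those for queries, whereas the bound of [JS21] is worst-case. The algorithm of [EHL26] also handles larger global edge cuts than ours. I have not optimized the exponent of the logarithm, which is large.

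For vertex sets $A,B$, let $\mu_G(A,B)$ be the minimum size of a vertex set meeting every $A$–$B$ path. This separator may contain vertices of $A\cup B$. Section 6 derives Theorem 1 from the following statement.

**Theorem 2.** Let $G$ be a simple graph on $n\ge2$ vertices that starts with $m$ edges and stays connected. After initialization in time $m\tau$, one can deterministically support, in amortized time $\tau$, edge insertions, edge deletions and the following query. Given $A,B$ of size at most $k+1$, return $\min(\mu_G(A,B),k+1)$, and a minimum separator if this value is at most $k$.

### Approach and credits

The cluster forest of [Tho00, WN13] is a hierarchy of connected subgraphs. We use a hierarchy of edge sets whose boundaries are *linked*. For cuts of size at most $k$, such a set behaves like a single hyperedge on its boundary.

In the multi-level sparsifiers of [JS21] and the expander hierarchy of [GRST21], one change at a level causes several changes at the next. These factors multiply to $n^{o(1)}$.

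We avoid this by never pruning. Between rebuilds, clusters are only split. Apart from isolating a deleted edge, we split only along a separator that is sparse at that moment, or along a separator of size at most $k$ that makes measurable progress. As a result, the size of each level is at most a quarter of the size of the level below, plus a term proportional to the number of *original* operations (Lemma 10).

The main difficulty is finding these separators. Section 3 gives a dynamic algorithm that either finds a sparse separator or certifies that every separator of size at most $k$ has a small side. It never certifies expansion, so it needs no expander decomposition. Instead, it keeps many connected *cores* with little overlap and routes the whole hypergraph to each core. Any $k$ vertices miss some core, and the routing to that core bounds the other side of the separation. Section 4 then restores linkedness by local search.

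Several ideas come from earlier work.

- Replacing linked edge sets by hyperedges, and counting splits with an exponential potential, follow Korhonen [Kor25].
- Unbreakability comes from parameterized algorithms [CCHPP16].
- The rebuilding schedule is as in [MP26].
- Maintaining a decomposition through actual sparse cuts appears in [HKPW23].
- The core construction resembles the cut-matching game [KRV09].
- The routing uses labels as in push–relabel [GT88], and the local flow computation is in the style of [OZ14].

We use two algorithms as black boxes, besides augmenting paths.

- A spanning forest can be maintained deterministically in $O(\log^2 n)$ amortized time per edge update [HLT01]. Euler tour trees then give the weight of a component and list its nodes.
- A breadth-first tree of depth $d$ in an $m$-edge graph can be maintained under deletions in total time $O(md)$ [ES81].

All dictionaries are balanced search trees. Logarithms have base 2.

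## 2. Preliminaries

A *hypergraph* $X$ is a family of nonempty vertex sets, called hyperedges, with repetitions allowed. A graph is a special case. An *incidence* is a pair $(v,Y)$ with $v\in Y\in X$. Paths and walks are taken in the bipartite incidence graph. Their "vertices" are only the vertices of $X$ on them, not the hyperedges.

For $S\subseteq X$, let $V(S)$ be the union of its hyperedges, and put

$$\operatorname{vol}(S)=\sum_{Y\in S}|Y|,\qquad \operatorname{sep}(S)=V(S)\cap V(X\setminus S),\qquad \operatorname{bal}(S)=\min\{\operatorname{vol}(S),\operatorname{vol}(X\setminus S)\}.$$

We call $S$ and $X\setminus S$ the two *sides*. For $A,B\subseteq V(X)$,

$$\mu_X(A,B)=\min_{S\subseteq X}|F(S)|,\quad\text{where } F(S)=(V(S)\cup A)\cap(V(X\setminus S)\cup B).\tag{1}$$

Indeed, every $F(S)$ meets all $A$–$B$ paths. Conversely, given a separator $F$, let $S$ consist of the hyperedges containing a vertex reachable from $A\setminus F$ without meeting $F$. Then $F(S)\subseteq F$.

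### Linked sets

A set $T\subseteq V(X)$ of *terminals* is **linked** in $X$ if

$$\mu_X(A,B)\ge\min(|A|,|B|,k+1)\quad\text{for all }A,B\subseteq T.$$

The *surplus* of $S\subseteq X$ is $\sigma(S)=|V(S)\cap T|-|\operatorname{sep}(S)|$. Call $S$ a *violation* if $|\operatorname{sep}(S)|\le k$, $\sigma(S)>0$ and $\sigma(X\setminus S)>0$.

**Lemma 3.** $T$ is linked if and only if there is no violation. Moreover, if $A,B\subseteq T$ and $|F(S)|<\min(|A|,|B|,k+1)$, then $S$ is a violation.

*Proof.* If $S$ is a violation, take $A=V(S)\cap T$ and $B=V(X\setminus S)\cap T$. Then $F(S)=\operatorname{sep}(S)$, so $T$ is not linked.

Now suppose $|F(S)|<\min(|A|,|B|,k+1)$. The set $F(S)$ contains the disjoint sets $\operatorname{sep}(S)$ and $A\setminus V(S)$. Hence $|\operatorname{sep}(S)|\le k$ and

$$|V(S)\cap T|\ge|A|-|F(S)|+|\operatorname{sep}(S)|>|\operatorname{sep}(S)|.$$

The same argument applies to $X\setminus S$ and $B$. By (1), this also proves the remaining direction. ∎

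**Lemma 4 (substitution).** Let $X$ be a graph with terminals $T$, and let $\mathcal P$ be a partition of its edges. For each $Y\in\mathcal P$, let $\partial Y$ be a nonempty set that is linked in $Y$ and contains $V(Y)\cap(V(X\setminus Y)\cup T)$. Let $H$ be the hypergraph with hyperedges $\partial Y$, $Y\in\mathcal P$. Then for all $A,B\subseteq T$,

$$\min(\mu_X(A,B),k+1)=\min(\mu_H(A,B),k+1).$$

Every $A$–$B$ separator in $H$ is also one in $X$.

*Proof.* If $S$ is a union of parts, then $F(S)$ is the same in $X$ and in $H$. This gives $\mu_X\le\mu_H$ and the last statement.

Now take $S\subseteq X$ with $|F(S)|\le k$, and a part $Y$. The set $D=V(Y\cap S)\cap V(Y\setminus S)$ is contained in $F(S)$. By Lemma 3, one of $V(Y\cap S)$ and $V(Y\setminus S)$ contains at most $|D|$ vertices of $\partial Y$. By symmetry, assume it is the first. We have

$$F(S\setminus Y)\subseteq(F(S)\setminus D)\cup(V(Y\cap S)\cap\partial Y).$$

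To see this, let $v\in F(S\setminus Y)$. If $v\in V(Y\cap S)$, then $v\in\partial Y$, because $v\in V(S\setminus Y)\cup A$. Otherwise $v\in F(S)\setminus D$.

So $Y$ can be moved entirely to one side without increasing $|F(S)|$. Do this for every part. ∎

### Changes to a hypergraph

We consider four kinds of *change*. Each has a *size* and *touches* some vertices.

- **Division.** A hyperedge $Y$ is replaced by $Y_1,Y_2$, where $Y\subseteq Y_1\cup Y_2$ and $|Y_1|\ge|Y_2|\ge1$. Every vertex of $(Y_1\cup Y_2)\setminus Y$ is new and lies in both parts. The part $Y_1$ keeps the identity of $Y$, and $Y_2$ is a new hyperedge. The size is $|Y_2|$, and the vertices of $Y_2$ are touched.
- **Extension.** A new vertex is added to one hyperedge. The size is 1, and this vertex is touched.
- **Terminal addition.** A vertex becomes a terminal. The size is 1, and this vertex is touched.
- **Removal.** A set $S$ with $0<\operatorname{vol}(S)\le\operatorname{vol}(X)/2$ is removed, and the vertices of $\operatorname{sep}(S)$ become terminals. The size is $\operatorname{vol}(S)$, and $V(S)$ is touched.

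A change of size $s$ touches at most $s$ vertices. It deletes at most $s$ incidences and creates at most $2s$, all at touched vertices. It raises the degree of an existing vertex by at most one.

The *input size* of a run is the initial volume plus the total size of all changes.

The algorithms of the next two sections respond after initialization and after every change. Each response either certifies a property or *reports* a set $S$. After a report, the next change is always the removal of the side of $S$ with smaller volume.

## 3. Certifying unbreakability

Assume all volumes are at most $2^\ell$, for an integer $\ell\ge1$, and let $1/\varphi$ be a positive integer. Call $S$ **sparse** if $\operatorname{bal}(S)>0$ and $|\operatorname{sep}(S)|\le\varphi\operatorname{bal}(S)$. Call $X$ **$Q$-unbreakable** if $|\operatorname{sep}(S)|\le k$ implies $\operatorname{bal}(S)\le Q$.

In this section, "poly" denotes a fixed polynomial in $k,\ell,1/\varphi$. Set

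$$h=8\ell/\varphi+2,\quad \theta=256\ell h/\varphi,\quad r=2k\theta,\quad C=64hr/\varphi,\quad Q_0=khC.$$

**Proposition 5.** There is a deterministic algorithm that, in each response, either reports a sparse set or certifies that $X$ is $Q_0$-unbreakable. Its total time is poly times the input size.

We need two lemmas. The first is the usual ball-growing argument.

**Lemma 6.** Suppose the hyperedges have labels in $\{0,\dots,h\}$, and both $0$ and $h$ occur. Let $X_i$ and $X_{\ge i}$ be the sets of hyperedges with label $i$ and with label at least $i$. Then for some $1\le i<h$,

$$\operatorname{vol}(X_i)\le(\varphi/4)\operatorname{bal}(X_{\ge i}).$$

*Proof.* Suppose not. Then for each $1\le i<h$, adding layer $i$ multiplies either the volume below it or the volume above it by more than $1+\varphi/4\ge2^{\varphi/4}$. Each alternative can occur at most $4\ell/\varphi$ times. But there are $8\ell/\varphi+1$ such layers. ∎

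### 3.1 Routing to a shrinking set

**Lemma 7.** Suppose $X$ always has volume at most $2M$ and undergoes changes of total size at most $M$. Let $D\subseteq X$ be a set of *sinks* that may lose members at each change, never gains any, and always has $\operatorname{vol}(D)\ge M/(4r)$.

In total time $M\cdot\mathrm{poly}$, one can respond each time in one of two ways:

- report a sparse set; or
- hold, for every incidence $(u,Y)$ with $Y\notin D$, a walk from $Y$ to a sink, called its *route*, such that every vertex lies on at most $hC$ routes.

*Proof.* Each hyperedge has a label in $\{0,\dots,h\}$, and exactly the sinks have label 0. All other labels start at 1. Each pair $(v,i)$ with $1\le i<h$ has a counter, initially 0. The pair is *saturated* when its counter equals $C$. We maintain the following invariant.

> (∗) If $v$ lies in a hyperedge of label greater than $i$ and in a hyperedge of label less than $i$, then $(v,i)$ is saturated.

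**Finding a route.** While no label equals $h$, take an incidence $(u,Y)$ that needs a route, and walk from $Y$.

At a hyperedge $Y'$ of label $i\ge1$, look for $v\in Y'$ such that $(v,i)$ is unsaturated and $v$ lies in a hyperedge of smaller label. If there is one, move to that hyperedge. This step *uses* $(v,i)$. If there is none, raise the label of $Y'$ by one and abandon the attempt. This preserves (∗).

When the walk reaches a sink, store it and increment the counters it used.

**Overflow.** When some label equals $h$, take $i$ from Lemma 6 and put $S=X_{\ge i}$. Let $a$ be the number of saturated pairs $(v,i)$. By (∗),

$$|\operatorname{sep}(S)|\le\operatorname{vol}(X_i)+a.$$

If $a\le(\varphi/2)\operatorname{bal}(S)$, then $S$ is sparse and we report it. Otherwise we *reset* $S$ and continue. A reset does three things:

- it sets all labels in $S$ to $i$;
- it zeroes all counters $(v,i')$ with $i'\ge i$;
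- it discards all routes starting in $S$.

After a reset, (∗) is unaffected for indices below $i$ and is vacuous for the others.

**Changes.** Discard a route if its incidence is deleted, if it contains a touched vertex, or if its last hyperedge leaves $D$. Do not decrease any counter.

A hyperedge leaving $D$ gets label 1. In a division, $Y_2$ gets the label of $Y$, or label 1 if $Y$ was a sink. These steps preserve (∗). For a new vertex, this holds because the labels of its hyperedges differ by at most one.

**Congestion.** A stored route that used $(v,i)$ starts at a hyperedge of label at least $i$. This is true when the route is created, and a label decreases only when the routes starting there are discarded. So whenever a counter is zeroed, all routes that used it are discarded. Hence at most $C$ stored routes use any pair, and at most $hC$ contain any vertex.

**Number of routes.** Let $\rho$ be the number of routes ever created. The counters are incremented at most $h\rho$ times.

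In a reset, $D\subseteq X\setminus S$, so $\operatorname{bal}(S)\ge\operatorname{vol}(S)/(8r)$. The reset therefore lowers the sum of the counters by at least

$$Ca>C\varphi\operatorname{vol}(S)/(16r)=4h\operatorname{vol}(S).$$

Thus the volumes of all reset sets sum to at most $\rho/4$. In particular, resets discard at most $\rho/4$ routes.

At most $4M$ incidences ever exist. Touched vertices cause at most $MhC$ discards. A departing sink $Y$ causes at most $|Y|hC$ further discards, for a total of at most $4MhC$. Hence

$$\rho\le4M+5MhC+\rho/4,$$

and $\rho=O(MhC)$.

**Time.** Keep the hyperedges at each vertex ordered by label. Keep the hyperedges, volumes and nonzero counters grouped by label.

Raising the label of $Y'$ costs $O(|Y'|)$ dictionary operations. A vertex rejected by $Y'$ remains unusable for $Y'$ until $Y'$ is raised or reset, so it need not be examined again before then. Between resets containing it, a hyperedge is raised at most $h$ times.

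All raises and rejections therefore cost $O(h(M+\rho))$ operations. Each attempt costs $O(h)$ further operations and ends in a raise or a new route. Resets are covered by the bounds above, and a report is charged to the removal that follows it. ∎

### 3.2 Proof of Proposition 5

We work in *phases*. Let $M$ be the volume at the start of a phase, and set

$$z=\lfloor M/r\rfloor,\qquad p=\lfloor\varphi z/(64h)\rfloor.$$

When a change would bring the total size of the changes in the phase above $p/4$, we apply it and start a new phase from scratch.

If $p=0$, then $M<C\le Q_0$. We certify at once, and the next change ends the phase. So assume $p\ge1$. Then $z\ge0.9M/r$ and $p\le z/640$, and the volume stays in $[0.9M,1.1M]$ throughout the phase.

**Cores.** Choose $r$ disjoint sets of $z$ incidences each. Those in the $j$-th set are the *tokens* of core $j$. A token $(v,Y)$ sits on $Y$ and disappears if that incidence is deleted. Each core always has at least $0.9z$ tokens.

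Core $j$ is a subgraph $K_j$ of the incidence graph. Initially it consists of the hyperedges carrying its tokens, as isolated nodes. Deleted incidences and hyperedges are also deleted from $K_j$.

A vertex is *full* once it has belonged to $\theta$ cores during the phase. If a component of $K_j$ carries more than $z/2$ tokens of core $j$, its hyperedges form the *anchor* of that core.

**Repairs.** While a core has no anchor and has not been abandoned, we repair it as follows.

Partition its components into two groups, each carrying at least $z/5$ of its tokens. This is possible: take one component with at least $z/5$ tokens if there is one, and otherwise accumulate components greedily.

Greedily find paths in $X$ from a token of the first group to a token of the second. Each path must have fewer than $h$ vertices and avoid all full vertices. Different paths of this repair must share no vertex and no end token, although they may share hyperedges. There are two outcomes.

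- If we find $p$ paths, we add them to $K_j$. The repair is *successful*.
- If we get stuck earlier, we add nothing and *abandon* the core. Let $R_j$ be the set of vertices on the paths found. Let $A_j,B_j$ be the unused tokens of the two groups.

A repair takes $O(Mh)$ time using [ES81]. Attach a node for each token to its hyperedge, and join the two groups of token nodes to a source and a target. Repeatedly take a shortest path and delete its vertices and its two tokens.

**Claim.** The successful repairs of one core add at most $2z\ell$ paths during a phase.

*Proof.* Call an added path *lasting* if none of its incidences or end tokens is deleted during the phase. At most $p/4$ incidences are deleted, and each spoils at most two paths of any one repair. So each successful repair has at least $p/2$ lasting paths.

View the lasting paths as the edges of a growing graph on the $z$ original tokens. The edges from one repair form a matching. Each of them joins two different components of the preceding graph, because all earlier lasting paths lay in $K_j$ at that time. For each such edge, the component of at least one endpoint at least doubles in size.

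Hence the sum over all tokens of the logarithm of the component size grows by at least $p/2$ per successful repair. This sum never exceeds $z\ell$. ∎

By the claim, each core uses at most $2z\ell h$ vertices. So the number of full vertices is at most

$$2rz\ell h/\theta\le\varphi M/128.\tag{2}$$

**Case 1: fewer than $r/2$ cores are abandoned.** For each remaining core, run Lemma 7 with its anchor as the sink set. Restart this run whenever the core has been repaired. Between repairs the anchor only shrinks, and its volume exceeds $z/2\ge M/(4r)$, so the lemma applies.

If any run reports a sparse set, we report it. Otherwise we certify that $X$ is $Q_0$-unbreakable.

To justify this, let $|\operatorname{sep}(S)|\le k$. The set $\operatorname{sep}(S)$ meets at most $k\theta=r/2$ cores, so it misses some remaining core. The anchor of that core is connected through vertices outside $\operatorname{sep}(S)$, so it lies entirely on one side. Every incidence on the other side has a route passing through $\operatorname{sep}(S)$. That side therefore has volume at most $khC=Q_0$.

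**Case 2: the number of abandoned cores reaches $r/2$.** We stop repairing and construct a sparse set.

Let $R$ consist of the full vertices, the vertices touched during the phase, and all the sets $R_j$. By (2),

$$|R|\le\varphi M/128+p/4+rph/2\le\varphi M/40.$$

For an abandoned core $j$, each of $A_j,B_j$ still has at least $z/5-p-p/4\ge z/6$ tokens. Every current path between $A_j$ and $B_j$ that avoids $R$ has at least $h$ vertices. This is because such a path avoids all touched vertices, so it was available when the repair got stuck.

Start with $S=\emptyset$. Process the abandoned cores one at a time, stopping as soon as $\operatorname{vol}(S)\ge M/20$. Skip core $j$ if $S$ already carries all of $A_j$ or all of $B_j$.

Otherwise work in $X'=X\setminus S$. Label each hyperedge by the minimum number of vertices on a path to it from $A_j$ that stays in $X'$ and avoids $R$, capped at $h$. Both labels $0$ and $h$ occur. The labels at a vertex outside $R$ differ by at most one.

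Apply Lemma 6 in $X'$, and move the smaller side $S'$ of the resulting partition into $S$. The separator of $S'$ in $X'$ has at most $(\varphi/4)\operatorname{vol}(S')$ vertices outside $R$. After this step, $S$ carries all of $A_j$ or all of $B_j$.

Since $(r/2)(z/6)\ge M/20$, the process does reach $\operatorname{vol}(S)\ge M/20$. Just before the last step, $\operatorname{vol}(X')\ge0.85M$, and that step moves at most half of this volume. So at the end, $\operatorname{bal}(S)\ge M/20$ and $\operatorname{vol}(S)\le2\operatorname{bal}(S)$. Therefore

$$|\operatorname{sep}(S)|\le\varphi M/40+(\varphi/4)\operatorname{vol}(S)\le\varphi\operatorname{bal}(S).$$

We report $S$. The ensuing removal has size at least $M/20>p/4$, so it ends the phase.

**Time.** Each core has at most $2z\ell/p+1\le\mathrm{poly}$ repairs. Between repairs, we maintain its components and list the hyperedges leaving its anchor using [HLT01]. Together with Lemma 7, a phase costs $M\cdot\mathrm{poly}$.

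The first phase is charged to the initial volume. Suppose a phase receives changes of total size $s$, including the change that ends it. Then $s\ge\max(1,p/4)$, so $M\le s\cdot\mathrm{poly}$. The next phase starts with volume at most $M+2s$, and we charge it to these changes. ∎

## 4. Keeping the terminals linked

Let $q\ge\max(k,2)$ be an integer. Call $S\subseteq X$ **admissible** if at least one of the following holds:

- **(a)** $S$ is sparse;
- **(b)** $|\operatorname{sep}(S)|\le k$ and $\operatorname{bal}(S)\ge q$;
- **(c)** $|\operatorname{sep}(S)|\le k$, $\sigma(S)>0$ and $\operatorname{vol}(X\setminus S)\ge q$;
- **(d)** $S$ is a violation.

**Proposition 8.** Suppose every nonterminal always has degree at most $q$. There is a deterministic algorithm that, in each response, either reports an admissible set or certifies that $T$ is linked. Its total time is $q^{O(k)}\mathrm{poly}(k,\ell,1/\varphi)$ times the input size.

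### 4.1 Chips and seeds

The vertices of $V(S)\setminus\operatorname{sep}(S)$ are *private* to $S$. Note that $\sigma(S)$ is the number of private terminals minus the number of nonterminals in $\operatorname{sep}(S)$.

The *atoms* of $S$ are its connected components when two hyperedges are considered adjacent if they share a private vertex. If $S'$ is a union of atoms of $S$, then a vertex of $V(S')$ is private to $S'$ exactly when it is private to $S$.

A **chip** is a set $S$ with the following properties:

- $|\operatorname{sep}(S)|\le k$ and $\sigma(S)>0$;
- $S$ has at most $k+1$ atoms;
- $S$ cannot be partitioned into two nonempty parts that share only vertices of $T\cap\operatorname{sep}(S)$.

**Lemma 9.**

1. Every $S$ with $|\operatorname{sep}(S)|\le k$ and $\sigma(S)>0$ contains a chip.
2. Given a hyperedge $Y$, one can compute in $q^{O(k)}$ dictionary operations a list $\mathcal L(Y)$ of subsets of $X$ with the following property. For every chip $S\ni Y$ of volume less than $q$, the list contains $S$. For every other chip $S\ni Y$, it contains a subset of $S$ of volume at least $q$.

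*Proof.* (1) Take a minimal union of atoms of $S$ with positive surplus. Each of its atoms has a private terminal, since dropping an atom without one does not decrease the surplus. Any $k+1$ such atoms have surplus at least $(k+1)-k>0$, so there are at most $k+1$ atoms.

If there were a forbidden partition, its two parts would be unions of atoms, and their surpluses would add up to the total. One part would have positive surplus, contradicting minimality.

(2) Explore all branches of the following process, starting from $S'=\{Y\}$.

While $V(S')$ has an undecided vertex, take the first such vertex $v$ and declare it either *private* or *separating*. At most $k$ vertices may be declared separating. If $v$ is declared private, add its hyperedges to $S'$ one at a time.

When all vertices are decided, either output $S'$ or *jump*. A jump adds one hyperedge at a separating nonterminal and then continues the process. At most $k$ jumps are allowed.

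At any point, as soon as $\operatorname{vol}(S')\ge q$, output $S'$ and stop the branch.

A branch has fewer than $q$ declarations, and each jump has at most $kq$ choices. So there are $q^{O(k)}$ branches.

Given a chip $S\ni Y$, follow the branch that declares vertices according to $S$. It keeps $S'\subseteq S$. When all vertices are decided, $S'$ is a union of atoms of $S$. If $S'\ne S$, the last chip condition provides a jump into a new atom of $S$. At most $k$ jumps are needed. ∎

We call the listed sets of volume at least $q$ *seeds*. For a listed set of smaller volume, stored degrees let us check in $O(q)$ dictionary operations whether $|\operatorname{sep}|\le k$ and $\sigma>0$.

### 4.2 Proof of Proposition 8

Put $Q=\max(Q_0,q)$ and $W=(k+1)(Q+1)$. Run Proposition 5 and pass on its reports, which have type (a). When it certifies, proceed according to the volume of $X$.

**Case 1: $\operatorname{vol}(X)\le2q$.** For all $A,B\subseteq T$ with $|A|=|B|\le k+1$, compute a minimizer in (1) by maximum flow. By Lemma 3, we either find a violation or know that $T$ is linked.

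**Case 2: $2q<\operatorname{vol}(X)\le W+q$.** Compute $\mathcal L(Y)$ for every $Y$. If a listed set of volume less than $q$ has $|\operatorname{sep}|\le k$ and positive surplus, report it as type (c).

Otherwise, for each pair of disjoint seeds, use maximum flow to minimize $|\operatorname{sep}(S)|$ over the sets $S$ that contain the first seed and avoid the second. If the minimum is at most $k$, report $S$ as type (b).

If nothing is reported, $T$ is linked. Indeed, a violation would give two disjoint chips. Either one of them has volume less than $q$ and is listed, or both contain seeds, which the violation separates.

Cases 1 and 2 cost $q^{O(k)}\mathrm{poly}(k,\ell,1/\varphi)$ per response.

**Case 3: $\operatorname{vol}(X)>W+q$.** Call a chip *small* if its volume is at most $Q$. Since $X$ is $Q$-unbreakable, one side of any violation contains a small chip. It therefore suffices to make a report or to rule out all small chips.

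Throughout the run, in all three cases, we keep some hyperedges *marked*, with the invariant that **every small chip contains a marked hyperedge**. Initially all hyperedges are marked. After a change, we mark:

- every hyperedge that it created or modified;
- every hyperedge at a touched vertex whose new degree is at most $Q+1$.

A change of size $s$ creates $O(Qs)$ marks.

To check the invariant, consider a small chip after the change that contains none of these hyperedges. Its hyperedges are unchanged. Each of its touched vertices has degree greater than $Q$ both before and after the change. Such a vertex is a terminal and lies in the chip's separator at both times. Nothing has changed at its untouched vertices. So it was already a small chip before the change, and it contains an older mark.

In Case 3 we process the marked hyperedges $Y$ one at a time. First test the members of $\mathcal L(Y)$ of volume less than $q$, as in Case 2. Then, for each seed $S'\in\mathcal L(Y)$, look for a set $S\supseteq S'$ with

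$$(Q+1)|\operatorname{sep}(S)|+\operatorname{vol}(S)<W.\tag{3}$$

Any solution has $|\operatorname{sep}(S)|\le k$ and $q\le\operatorname{vol}(S)<W$, so we report it as type (b). Every small chip containing $S'$ satisfies (3). So if no test succeeds, $Y$ lies in no small chip, and we unmark it. When no marks remain, we certify that $T$ is linked.

It remains to solve (3) locally. In the incidence graph, give every vertex capacity $Q+1$, and leave hyperedges and incidences uncapacitated. Join a source to the hyperedges of $S'$ with infinite capacity. Join every hyperedge $Z$ to a target with capacity $|Z|$. The minimum cut value is exactly the minimum of the left side of (3).

Augment one unit at a time, stopping if the flow reaches $W$. End each search at the first hyperedge whose arc to the target is unsaturated. All other hyperedges reached are saturated, so their total volume is at most $W$. The computation thus takes $W^{O(1)}$ dictionary operations. If a search fails, the hyperedges it reached satisfy (3).

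Processing a marked hyperedge ends with an unmarking or a report. Charging it to the mark, or to the ensuing removal, gives the time bound. ∎

## 5. The hierarchy: proof of Theorem 2

Divide the operations, including queries, into *periods*. A period that starts with $m$ edges lasts $2^L$ operations, where $L\ge1$ is minimal with $m\le2^L$. Everything is rebuilt at the start of a period. We show that a period costs $2^L\tau$. This cost can be charged to the preceding period or to the initialization.

Set $\ell=L+2$ and

$$\gamma=3^{2k+2},\quad \Gamma=\gamma+2k\gamma+1,\quad \Lambda=1+2k\Gamma,\quad q=8(2k+1)\Lambda,\quad \varphi=\frac1{16\Lambda\ell}.$$

At most $2^{L+1}$ edges occur in a period, so all volumes below are at most $2^\ell$. Since $q=2^{O(k)}$ and $\ell=O(\log n)$, Proposition 8 costs $\tau$ per unit of input size.

### 5.1 Levels

Level $j\in\{0,\dots,L\}$ consists of a partition $\mathcal P_j$ of $E(G)$ into *clusters*, and a set of *pinned* vertices. The *boundary* $\partial X$ of a cluster $X$ consists of the vertices of $V(X)$ that are pinned at that level or are incident with an edge outside $X$. Let $H_j$ be the hypergraph of the boundaries at level $j$.

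One fixed root vertex is pinned at every level. Since $G$ is connected, every boundary is nonempty.

At level 0, the clusters are the single edges and all vertices are pinned. For $j\ge1$ we maintain three invariants.

- **(I1)** $\mathcal P_{j-1}$ refines $\mathcal P_j$, and every vertex pinned at level $j$ is a vertex of $H_{j-1}$.
- **(I2)** Every vertex of degree greater than $q$ in $H_{j-1}$ is pinned at level $j$.

The *torso* of $X\in\mathcal P_j$ is the hypergraph of the boundaries of the level-$(j-1)$ clusters inside $X$. Its terminal set is $\partial X$.

- **(I3)** $\partial X$ is linked in the torso of $X$.

The two ends of a single edge are linked in that edge. So (I1), (I3) and Lemma 4 imply, by induction on $j$, that $\partial X$ is linked in the graph $X$ for every cluster $X$.

Level $j$ stores only $H_{j-1}$, its partition into torsos, and the boundaries. For each torso it runs an instance of Proposition 8, whose hypothesis holds by (I2).

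When an instance reports $S$, we **split** the cluster along $S$. The side of smaller volume is removed from the instance and gets a new instance. We continue until all instances certify, which restores (I3).

If $X$ is split into $X_1,X_2$, corresponding to $S$ and its complement, then the new boundaries are $(\partial X\cap V(X_i))\cup\operatorname{sep}(S)$. Consequently,

$$|\partial X_1|+|\partial X_2|\le|\partial X|+2|\operatorname{sep}(S)|,\qquad |\partial X_2|=|\partial X|-\sigma(S).\tag{4}$$

A split at level $j$ is a division in $H_j$. It can be carried out and described using $O(\operatorname{bal}(S))$ dictionary operations. Pinning a vertex at level $j$ either changes no boundary, or is a terminal addition in one torso and an extension in $H_j$.

### 5.2 Operations

Level $j\ge1$ is rebuilt every $t_j=2^{L-j}$ operations. We call the time between its rebuilds an *epoch*. Rebuilds happen before the operation, in increasing order of $j$. Each epoch of level $j$ lies within one epoch of level $j-1$. The epoch of level 0 is the whole period.

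To rebuild level $j$, start with the single cluster $E(G)$, whose torso is $H_{j-1}$. Pin only the root and the vertices required by (I2). Then split until (I3) holds.

An operation names at most $2k+2$ vertices: the ends of an edge, or the set $A\cup B$. For $j=1,\dots,L$ in turn, do the following, restoring (I3) after each change.

1. Apply the divisions and extensions of $H_{j-1}$, in order, to the torsos containing them. Pin a vertex just before its degree in $H_{j-1}$ would exceed $q$.
2. Pin the named vertices.
3. If the operation deletes an edge $e$, then $\{e\}$ is by now a cluster of level $j-1$. Unless it is already a cluster of level $j$, split it off. Call this split *forced*. Its separator has size at most 2.

For an insertion or deletion of $e$, now add or remove the cluster $\{e\}$ at every level. Its ends are pinned, so no other boundary changes.

For a query, apply Lemma 4 to $G$, the partition $\mathcal P_L$ and the terminals $A\cup B$. It shows that a maximum flow computation in $H_L$ gives the answer and the separator.

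This proves correctness.

### 5.3 The levels shrink geometrically

For the analysis, regard a deleted edge as remaining a singleton cluster at each level until that level's epoch ends. This affects no other boundary, because its ends are pinned. With this convention, let $\beta_j$ be the total boundary size at level $j$. It is nondecreasing within an epoch, and $\operatorname{vol}(H_j)\le\beta_j$.

Fix a moment, and consider the current epoch of level $j$ up to that moment. At level $j-1$, retain only those deleted edges that were deleted during this epoch of level $j$.

For an edge set $X$ that is a union of current level-$(j-1)$ clusters, let its *weight* $w(X)$ be the sum of their current boundary sizes. Weights are additive, and the total weight $N$ is at most $\beta_{j-1}$.

Level $j-1$ was not rebuilt during the epoch. So every cluster of level $j$ or $j-1$ that existed during the epoch has a weight. Splits and pins never decrease total boundary size. Hence the weight of a level-$j$ cluster bounds the volume that its torso had at any time in the epoch. Likewise, the weight of a level-$(j-1)$ cluster bounds its boundary size at any time in the epoch.

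We use two standard facts about repeatedly splitting sets of positive integer weight and total weight $N$.

- **(S1)** The weights of the lighter parts sum to at most $N\ell$, because each unit of weight is in the lighter part at most $\log N$ times.
- **(S2)** At most $N/q$ splits have both parts of weight at least $q$, because the minimal sets of weight at least $q$ are disjoint.

**Lemma 10.** For $j\ge1$, at all times,

$$\beta_j\le\beta_{j-1}/4+(2k+9)\Lambda t_j.$$

*Proof.* Write $t=t_j$. View the epoch as starting from one cluster with no pins and empty boundary. At most $1+N/q+(2k+2)t$ vertices are pinned, and each pin increases $\beta_j$ by at most 1. Each insertion increases it by 2. By (4), each split increases it by at most $2|\operatorname{sep}(S)|$.

Call a cluster *heavy* if its weight is at least $q$. Call a split *paid* if it is forced, or sparse, or has $|\operatorname{sep}(S)|\le k$ and two heavy parts. By (S1) and (S2), the separators of the paid splits have total size at most $2t+\varphi N\ell+kN/q$.

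Let $J$ be the sum of 1 for each pin, 2 for each insertion, and $2|\operatorname{sep}(S)|$ for each paid split. Then

$$J\le(2k+1)N/q+2\varphi\ell N+(2k+9)t=\frac{N}{4\Lambda}+(2k+9)t.\tag{5}$$

Every unpaid split has type (c) or (d) and has at most one heavy part. To count these splits, define

$$g(b)=\begin{cases}3^b-1,&0\le b\le2k+2,\\ \gamma(b-2k-1)-1,&b\ge2k+2.\end{cases}$$

This integer sequence is increasing and convex, has $g(0)=0$, and has increments at most $\gamma$. In particular it is superadditive. By (4), any split therefore increases $\sum_X g(|\partial X|)$ by at most $2\gamma|\operatorname{sep}(S)|$. Moreover,

$$b_1,b_2<b\ \text{ and }\ b_1+b_2\le b+2k\quad\Longrightarrow\quad g(b_1)+g(b_2)\le g(b)-1.\tag{6}$$

To verify (6), assume $b_1\le b_2$.

- If $b\le2k+2$, then $g(b_1)+g(b_2)\le2(3^{b-1}-1)<g(b)$.
- If $b>2k+2$ and $b_1\le2k+1$, then $g(b_1)<\gamma$ and $g(b_2)\le g(b)-\gamma$.
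- If $b_1\ge2k+2$, then $g(b_1)+g(b_2)\le\gamma(b-2k-2)-2<g(b)$.

Consider the potential

$$\Phi=\sum_{X\in\mathcal P_j}g(|\partial X|)+(2k\gamma+1)\sum_{\text{heavy }X\in\mathcal P_j}|\partial X|.$$

It starts at 0 and is nonnegative. Pins, insertions and paid splits increase it by at most $\Gamma J$ in total. Every unpaid split decreases it by at least 1, as follows.

- **Type (d).** By (4), both new boundaries are smaller than the old one. The first sum drops by (6). The second sum does not increase, since at most one part is heavy.
- **Type (c).** The complement of $S$ is heavy, so $S$ is not. By (4), the second sum drops by $\sigma(S)\ge1$. The first sum increases by at most $2k\gamma$.

So there are at most $\Gamma J$ unpaid splits, and each increases $\beta_j$ by at most $2k$. Hence $\beta_j\le(1+2k\Gamma)J=\Lambda J$. Now apply (5) and $N\le\beta_{j-1}$. ∎

We have $\beta_0\le4\cdot2^L$. By Lemma 10 and induction,

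$$\beta_j\le2(2k+9)\Lambda\cdot2^{L-j}=2^{O(k)}\,t_j.\tag{7}$$

### 5.4 Running time

Consider one epoch of level $j$, with weights taken at its end. The total input size of all its instances of Proposition 8 is $O(N\ell)$:

- The initial torso, the inserted edges, the extensions and the terminal additions contribute $O(N)$.
- The divisions contribute at most $N\ell$, by (S1) applied to the splits of level $j-1$.
- The removals, and the initial volumes of the instances they create, contribute at most $2N\ell$, by (S1) applied to the splits of level $j$.

By (7), $N\le2^{O(k)}t_j$. So the epoch costs $t_j\tau$, including the rebuild and all bookkeeping. Summing over all epochs and over the $L=O(\log n)$ levels gives $2^L\tau$ for the period.

Finally, (7) gives $\operatorname{vol}(H_L)=2^{O(k)}$, so the flow computation of a query fits within the bound. This proves Theorem 2. ∎

## 6. Proof of Theorem 1

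**Disconnected graphs.** Add a vertex $a$ adjacent to all vertices, obtaining a connected graph $G^+$. Then

$$\mu_{G^+}(A\cup\{a\},B\cup\{a\})=\mu_G(A,B)+1.$$

Using the parameter $k+1$, Theorem 2 thus holds for arbitrary graphs, with initialization time $(n+m)\tau$.

**Vertex failures.** The vertices $s,t$ are connected in $G-F$ exactly when $\mu_G(F\cup\{s\},F\cup\{t\})>|F|$.

**Protected vertices.** To *protect* a vertex, replace it by $k+1$ copies with the same neighbours. Let $A,B$ be the sets of copies of two protected vertices. A minimum $A$–$B$ separator of size at most $k$ contains no copy of any protected vertex. Indeed, some other copy of the same vertex is outside the separator and can replace that copy on any path.

**Pairwise edge connectivity.** Subdivide every edge and protect every original vertex. By the preceding observation, minimum separators of size at most $k$ between the copies of $s$ and the copies of $t$ are exactly the minimum $s$–$t$ edge cuts of that size.

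An update of $G$ causes $2(k+1)$ updates. Subdivision vertices are taken from a pool of isolated vertices. When the pool runs out, we double its size and rebuild.

**Pairwise vertex connectivity.** Number the vertices $1,\dots,n$. For each prime $\pi$ among the first $2k\lceil\log n\rceil+1$ primes, and each pair of residues $x,y$, form the set

$$U=\{v: v\equiv x\text{ or }v\equiv y\pmod\pi\}.$$

There are $(k\log n)^{O(1)}$ such sets. For each one, maintain the graph obtained from $G$ by protecting all vertices of $U$. An update of $G$ causes at most $(k+1)^2$ updates in each of these graphs.

For nonadjacent $s,t$, query their copies in every graph with $s,t\in U$, and take the smallest answer. Every separator returned is an $s$–$t$ vertex cut of $G$.

Conversely, let $F$ be an $s$–$t$ vertex cut with $|F|\le k$. There are at most $2k$ differences $s-f$ and $t-f$ with $f\in F$. Each is nonzero and has at most $\log n$ prime factors, so one of our primes divides none of them. For that prime, the residues of $s$ and $t$ define a set $U$ that contains $s,t$ and avoids $F$. The corresponding query returns at most $|F|$.

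If $s,t$ are adjacent, temporarily delete the edge $st$ and add one to the answer, capped at $k+1$. The cut then includes this edge.

**Global connectivity.** We describe the vertex version. The edge version is the same, with $\lambda$ in place of $\kappa$. Assume $n\ge k+2$, since otherwise we can recompute from scratch.

For each $c\in\{1,\dots,k+1\}$, keep a set $Z_c$ of *ghost* edges, disjoint from $E(G)$, such that $G+Z_c$ is $c$-connected. Maintain the pairwise structure on $G+Z_c$. Initially, $Z_c$ consists of all pairs that meet a fixed set of $c$ vertices. An edge deleted from $G$ becomes a ghost. An edge inserted into $G$ stops being a ghost if it was one.

To test whether $G$ is $c$-connected, repeatedly remove a ghost $uv$ and query $\kappa(u,v)$ in the resulting graph.

- If the value is at least $c$, the graph is still $c$-connected, because any new cut of size less than $c$ would separate $u$ from $v$. Discard the ghost permanently.
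- Otherwise, restore the ghost and return the cut found. It has size less than $c$ and also disconnects $G$.

If no ghosts remain, $G$ is $c$-connected. Each ghost is discarded at most once after its creation, so a test uses $O(1)$ pairwise operations, amortized.

The smallest $c$ for which the test fails gives $\kappa(G)=c-1$ and a minimum cut. If no test fails, then $\kappa(G)\ge k+1$. ∎
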